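# Saturation at regular weights and Kostant's conjecture on $V_\rho\otimes V_\rho$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geometric invariant theory decides whether a tensor product of irreducible representations has an invariant vector after the highest weights are multiplied by some positive integer. We prove that for the classical groups no multiple is needed, provided that the weights sum to an element of the root lattice and two of them are regular. For these groups this proves a strengthened form of a conjecture of Kapovich and Millson. It also settles the remaining cases, types B and C, of Kostant's conjecture that $V_\rho\otimes V_\rho$ contains every $V_\nu$ with $\nu\le 2\rho$. For every simple group, under the root lattice condition, we show that a multiple at most 6 suffices, and that none is needed far from the chamber walls.

## 1. Introduction

Given a reductive subgroup of a semisimple group, which irreducible representations contain a vector fixed by it? Geometric invariant theory on flag varieties answers this only up to a multiple of the highest weight. Seppänen and Tsanov [ST] pose the question and obtain an answer of this kind for principal $SL_2$-subgroups. We study the exact question in its central case, that of tensor products.

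Let $G$ be a simply connected complex semisimple group of rank $r$, with root system $\Phi$, Weyl group $W$, root lattice $Q$ and weight lattice $P$. Let $\rho$ be the half-sum of the positive roots. Fix $s\ge3$. Let $\mathcal T$ be the monoid of tuples $\xi=(\lambda_1,\dots,\lambda_s)$ of dominant weights with
$$(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_s})^G\neq0 .$$
Call $\xi$ *feasible* if $N\xi\in\mathcal T$ for some $N\ge1$, and *admissible* if $\sum\lambda_i\in Q$. Both conditions are necessary for $\xi\in\mathcal T$. Feasibility means that the compact coadjoint orbits of the $\lambda_i$ contain elements with sum zero. It is decided by explicit linear inequalities [BS, BK06].

### Previous results

The following statements concern feasible admissible triples.

- In type A they all lie in $\mathcal T$ (Knutson–Tao [KT]).
- In general $k^2\xi\in\mathcal T$, where $k$ is the least common multiple of the coefficients of the highest root (Kapovich–Millson [KM08]). For $F_4,E_6,E_7,E_8$ this factor is $144,36,144,3600$.
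- One has $2\xi\in\mathcal T$ in type C (Belkale–Kumar [BK10], Sam [Sa]) and in type B (Hong–Shen [HS]). The factor 2 cannot be dropped.
- Kapovich and Millson [KM06] conjectured that $\xi\in\mathcal T$ (i) if $G$ is simply laced, and (ii) for any $G$, if all three weights are regular. They proved (ii) in rank two. A recent preprint of OpenAI [OAI] proves (i) in type D. To my knowledge, (ii) was open for $B_n$ and $C_n$ in general.

Kostant conjectured that $V_\nu\subset V_\rho\otimes V_\rho$ whenever $\nu$ is dominant and $2\rho-\nu$ is a sum of positive roots. Berenstein and Zelevinsky [BZ] proved this in type A. Chirivì, Kumar and Maffei [CKM] proved that $(\rho,\rho,\nu^*)$ is always feasible, and reported a computer verification of the conjecture in the exceptional types. Type D now follows from [OAI]. Types B and C remained open; see [BJ].

### New results

**Theorem 1.** *Let $G$ be simple of type A, B, C or D. If $\xi$ is feasible and admissible, and two of its weights are regular, then $\xi\in\mathcal T$.*

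This is new in types B and C, and in type D for $s>3$. Spin weights are included. One regular weight is not enough. In type $B_2$, the module $V_{(2,0)}\otimes V_{(2,0)}$ contains $V_{(2,0)}$ and $V_{(2,2)}$, but not $V_{(2,1)}$.

**Corollary 2 (Kostant's conjecture).** *For every simple $G$, the module $V_\nu$ occurs in $V_\rho\otimes V_\rho$ if and only if $2\rho-\nu$ is a sum of positive roots.*

*Proof.* Necessity is clear. For classical $G$, apply Theorem 1 to the feasible admissible triple $(\rho,\rho,\nu^*)$. The five exceptional types are the computation reported in [CKM]. ∎

In the same way, Theorem 1 and the feasibility theorem of Biswal and Jeralds [BJ] prove their conjecture for classical groups. It says that for $m\ge n\ge1$, the module $V_{m\rho}\otimes V_{n\rho}$ contains $V_\nu$ whenever $\nu$ is dominant and $\nu-m\rho$ is a weight of $V_{n\rho}$.

Two further results hold in all types.

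**Theorem 3.** *Let $G$ be simple, and let $\xi$ be feasible and admissible. Then $d\xi\in\mathcal T$ for some $d$ that equals $1$ or a coefficient of the highest root. In particular $d\le6$, and the uniform factors for $F_4,E_6,E_7,E_8$ drop to $12,6,12,60$.*

**Theorem 4.** *There is a constant $c=c(G,s)$ such that every feasible admissible $\xi$ with all $\lambda_i-c\rho$ dominant lies in $\mathcal T$.*

The analogous result in [KM06] requires $\xi$ to be far from every facet of the feasible cone. We do not prove conjecture (i) for $E_6,E_7,E_8$, nor conjecture (ii) for these groups or for $F_4$.

### Method and credit

Section 2 maximizes a convex functional over real Littelmann paths, so that the bends of the optimal path form a basis of roots. This idea, an analogue of the largest lifts of [KT], appears in [OAI, §2] for triples in types A and D. Folding of paths comes from [KM08]. We give a short proof for all root systems and show that it feeds directly into Littelmann's rule.

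For classical groups, what remains is a parity obstruction between two summands. In type D this obstruction also appears in [OAI], where it is removed by deforming paths. Our treatment, in Sections 3–6, is different. It expresses invariants by transversality of Lagrangian subspaces, in the spirit of the Pfaffians of [Sa], and uses an induction modelled on the Gallai–Edmonds theory of matchings. No proof below uses results of [KT] or [OAI].

## 2. A basis of roots

A tuple of arbitrary weights is called feasible if its tuple of dominant representatives is. A *root subsystem* is a subset of $\Phi$ stable under its own reflections. Put $E=P\otimes\mathbb R$, let $C$ be the closed dominant chamber, and let $\operatorname{dom}:E\to C$ be the folding map.

**Proposition 2.1.** *Let $\xi$ be feasible. There are $w_1,\dots,w_s\in W$ and linearly independent roots $\beta_1,\dots,\beta_r$ such that:*

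*(a) the tuple $(w_i\lambda_i)$ is feasible for every root subsystem $\Psi$ containing the $\beta_j$;*

*(b) if $d\ge1$ is an integer with $d\sum_i w_i\lambda_i\in\sum_j\mathbb Z\beta_j$, then $d\xi\in\mathcal T$.*

### 2.1. Littelmann's rule

For $\Theta=-\Theta\subset\Phi$, let $\ell_\Theta(v)$ count the positive roots $\alpha\in\Theta$ with $(\alpha,v)<0$. An *$a$-chain* is a sequence of steps $v\mapsto s_\beta v$, each of which lowers $\ell_\Phi$ by exactly one and satisfies $a\langle v,\beta^\vee\rangle\in\mathbb Z$.

A *path* for $\xi$ is a continuous piecewise linear map $\gamma:[1,s-1]\to E$ from $\lambda_1$ to a point of $-W\lambda_s$, whose velocity on $(i-1,i)$ lies in $W\lambda_i$. A *break* is a time $t\in(i-1,i)$ at which the velocity changes, say from $v^-$ to $v^+$. Its *local time* is $a=t-i+1$.

Littelmann's rule [Li], applied repeatedly, says that $\xi\in\mathcal T$ if and only if there is a path contained in $C$ that has an $a$-chain from $v^-$ to $v^+$ at every break.

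The next lemma lets us pass to singular weights.

**Lemma 2.2.** *Let $\mu$ be dominant and let $\tau$ cover $\sigma=s_\beta\tau$ in the Bruhat order of $W$. If $a\langle\tau\mu,\beta^\vee\rangle\in\mathbb Z$, there is an $a$-chain, possibly empty, from $\tau\mu$ to $\sigma\mu$.*

*Proof.* For any positive root $\eta$ with $(\eta,v)<0$ and any $s_\eta$-stable set $\Theta$,
$$\ell_\Theta(s_\eta v)\le\ell_\Theta(v),\qquad\text{strictly if }\eta\in\Theta. \tag{1}$$
Indeed, send a root $\alpha$ counted on the left to $s_\eta\alpha$ if that root is positive, and to $\alpha$ otherwise. This is an injection into the roots counted on the right, and it misses $\eta$.

Take $\Theta=\{\alpha:a\langle\tau\mu,\alpha^\vee\rangle\in\mathbb Z\}$, a root subsystem containing $\beta$, and put $\Theta'=\Phi\setminus\Theta$. Since $\tau$ covers $\sigma$, inequality (1) gives $\ell_{\Theta'}(\tau\rho)=\ell_{\Theta'}(\sigma\rho)$. No root of $\Theta'$ is orthogonal to $\tau\mu$ or $\sigma\mu$, so $\ell_{\Theta'}(\tau\mu)=\ell_{\Theta'}(\sigma\mu)$.

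Join $\tau\mu$ to $\sigma\mu$ by a saturated chain in the Bruhat order on their orbit under the Weyl group of $\Theta$. Each step lowers $\ell_\Theta$ by one. By (1), $\ell_{\Theta'}$ is monotone along the chain, hence constant. So the chain is an $a$-chain. ∎

### 2.2. Real paths

Now let the $\lambda_i$ be regular real dominant weights. Suppose that at each break $t$ of a path, $v^+$ is obtained from $v^-$ by a sequence of steps $v\mapsto s_\beta v$ with $(\beta,v)<0$. Call the path

- *decreasing* if the roots $\beta$ can be taken positive;
- *repulsive* if they can be taken with $(\beta,\gamma(t))>0$.

A decreasing path has boundedly many breaks. Hence uniform limits of decreasing paths are decreasing, and the decreasing paths for $\xi$ in $C$ form a compact set.

**Lemma 2.3.** *The decreasing paths in $C$ are exactly the paths $\operatorname{dom}\circ\gamma$ with $\gamma$ repulsive.*

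*Proof.* The conditions on endpoints play no role here. Let $\gamma$ be repulsive. After a small generic translation it is still repulsive, its breaks occur at regular points, and it crosses walls one at a time. Folding makes the roots at each break positive. It turns each wall crossing into a step $v\mapsto s_\alpha v$ with $\alpha$ simple and $(\alpha,v)<0$. So the folded path is decreasing. Now let the translation tend to zero.

Conversely, consider a break of a decreasing path at a point $z\in C$. Its roots satisfy $(\beta,z)\ge0$. In the product of their reflections, move those fixing $z$ to the left, conjugating the others. This writes $v^+=uv'$, where $u\in W$ fixes $z$, and $v'$ is obtained from $v^-$ by steps with $(\beta,v)<0<(\beta,z)$. Apply $u^{-1}$ to the rest of the path. The condition on these steps is $W$-invariant, so we can treat all breaks in turn. ∎

### 2.3. Proof of Proposition 2.1

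The monoid $\mathcal T$ is finitely generated and spans a cone with nonempty interior. We first replace $\xi$ by a rational interior point. We choose $(\lambda_1,\lambda_s)$ outside finitely many affine hyperplanes, which depend on the other weights and are specified below.

Littelmann's rule for a multiple of $\xi$ gives a decreasing path in $C$. By compactness and Lemma 2.3, some repulsive path $\gamma$ maximizes
$$F(\gamma)=\int_1^{s-1}|\gamma(t)|^2\,dt .$$
Let $t_1<\dots<t_m$ be its breaks, with jumps $\Delta_j=v_j^+-v_j^-$. Then $(\gamma(t_j),\Delta_j)>0$.

Move each $t_j$ to $t_j+\varepsilon u_j$, keeping the starting point and the sequence of velocities. For small $\varepsilon$ the breaks remain repulsive, and the endpoint moves by $-\varepsilon\sum u_j\Delta_j$. For $u\ne0$, differentiation in $\varepsilon$ gives
$$F'=-2\sum_j u_j\int_{t_j}^{s-1}(\gamma,\Delta_j)\,dt,\qquad
F''=2\sum_ju_j^2(\gamma(t_j),\Delta_j)+2\int_1^{s-1}\Big|\sum_{t_j<t}u_j\Delta_j\Big|^2dt>0. \tag{2}$$
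By maximality, the $\Delta_j$ are linearly independent.

**General position.** There are finitely many possible sequences of velocities. Fix one, and fix the element of $W$ carrying $-\lambda_s$ to the endpoint. Then $\lambda_1$ and the displacement $D=\gamma(s-1)-\lambda_1$ are independent coordinates on the space of pairs $(\lambda_1,\lambda_s)$.

If $m<r$, then $D$ lies in a proper affine subspace, which we exclude. So $m=r$. The times $t_j$ are then rational, and they are affine functions of $D$. Changing $\lambda_1$ with $D$ fixed translates the path. After excluding finitely many more hyperplanes, $\gamma$ is therefore regular at all breaks and integer times, and crosses walls one at a time.

**Each break is a Bruhat cover.** Use the positive system for which $\gamma(t_j)$ is dominant. Suppose that $v_j^-$ does not cover $v_j^+$. For $x=\sum x_l\Delta_l\in E$ put
$$Y(x)=2\int_{t_j}^{s-1}(\gamma,x)\,dt-2\sum_lx_l\int_{t_l}^{s-1}(\gamma,\Delta_l)\,dt .$$
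This linear form vanishes on $\Delta_j$. The ordering of the positive roots by decreasing $Y(\beta)/\operatorname{ht}(\beta)$ refines to a reflection order. By Dyer's theorem [Dy], every Bruhat interval has a saturated chain whose roots follow a prescribed reflection order.

Along such a chain from $v_j^-$ to $v_j^+$, each step adds a positive multiple of a positive root. So $Y$ first weakly increases and then weakly decreases. Its two end values agree. Hence any intermediate member $v$ satisfies $Y(v-v_j^-)\ge0$.

Insert the velocity $v$ at this break for a time $\varepsilon\geq 0$, and move the breaks linearly in $\varepsilon$ to restore the endpoint. The new path is repulsive. Formula (2), with the break counted as two breaks, gives $F'(0)=Y(v-v_j^-)\ge0$ and $F''>0$. This contradicts maximality.

Thus $v_j^+=s_{\beta_j}v_j^-$ for linearly independent roots $\beta_1,\dots,\beta_r$. Every break of $\operatorname{dom}\circ\gamma$ is a Bruhat cover, since the additional ones come from simple reflections at wall crossings.

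**The endpoint equation.** Put $w_1=1$. For $1<i<s$ let $w_i\lambda_i$ be the last velocity on $(i-1,i)$, and let $-w_s\lambda_s$ be the endpoint. Let $a_j$ be the local time of $t_j$, and put $c_j=a_j\langle v_j^+,\beta_j^\vee\rangle$. At local time $a$ in $(i-1,i)$, with current velocity $v$,
$$\gamma=\sum_{l<i}w_l\lambda_l+av-\sum_{\text{earlier breaks }j}c_j\beta_j .\qquad\text{In particular,}\quad\sum_{i=1}^s w_i\lambda_i=\sum_{j=1}^rc_j\beta_j. \tag{3}$$

If $\Psi$ contains the $\beta_j$, then $\gamma$ is also a repulsive path for $\Psi$. Fold it into a chamber of $\Psi$ by Lemma 2.3 and clear denominators. Littelmann's rule shows that $(w_i\lambda_i)$ lies in the feasible cone for $\Psi$.

**The limit.** Let these rational tuples converge to the given $\xi$. Pass to a subsequence along which all Weyl group elements, all roots, and the order of breaks and crossings are constant, and all times converge. The feasible cone for $\Psi$ is closed, which proves (a).

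Equations (3) persist in the limit. Under the hypothesis of (b), they give $dc_j\in\mathbb Z$, and then $d\gamma\equiv a\,dv \pmod P$ along the path. At a crossing of the wall $\alpha^\perp$, this gives $a\langle dv,\alpha^\vee\rangle\in\mathbb Z$. So every cover in $\operatorname{dom}\circ\, d\gamma$ satisfies the hypothesis of Lemma 2.2. Discard the covers at local times $0$ and $1$, and concatenate the chains that occur at equal times. Littelmann's rule gives $d\xi\in\mathcal T$. ∎

### 2.4. Proof of Theorem 3

By admissibility, $\sum w_i\lambda_i$ defines an element of the finite group $A=Q/\sum\mathbb Z\beta_j$. Let $d$ be its order. Then $d\xi\in\mathcal T$ by Proposition 2.1(b).

A character of $A$ has the form $e^{2\pi \sqrt{-1}(x,\cdot)}$ with all $(x,\beta_j)\in\mathbb Z$. Such an $x$ is a vertex of the arrangement of hyperplanes $(x,\alpha)\in\mathbb Z$. Under the affine Weyl group it is conjugate to $0$ or to some $\omega_i^\vee/n_i$, where $\sum n_i\alpha_i$ is the highest root. So every character has order $1$ or some $n_i$. Since $A$ is isomorphic to its dual, the same holds for its elements. ∎

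This also proves Theorem 1 in type A.

## 3. Indecomposable data for classical groups

Let $U\ne0$ be symplectic of dimension $2n$ (type C), orthogonal of dimension $2n$ (type D), or orthogonal of dimension $2n+1$ (type B). Let $G$ be $Sp(U)$ or $Spin(U)$. We allow the torus $D_1$, and we take $G$ trivial in type $B_0$.

Fix $\delta_1,\dots,\delta_s\in\{0,\frac12\}$ with $\sum\delta_i\in\mathbb Z$, all zero in type C. A *datum* on $U$ is a tuple of weights $\lambda_i\in(\delta_i+\mathbb Z)^n$, each taken up to the Weyl group. A datum of type C or D is *even* or *odd* according to the parity of the sum of all its coordinates. Every admissible tuple is, for suitable $\delta_i$, a datum that is even or of type B.

Concatenating coordinates defines direct sums of types C⊕C, D⊕D and D⊕B. A sum of feasible data is feasible, as one sees from block diagonal matrices. Call a datum *indecomposable* if it is feasible and is not a sum of two feasible data. A *neighbour* of a datum is obtained by changing one coordinate of one weight by $\pm1$.

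**Lemma 3.1.** *Let $\xi$ be indecomposable.*

*(a) If $\xi$ is even or of type B, then $\xi\in\mathcal T$.*

*(b) If $\xi$ is odd or of type B, then every neighbour of $\xi$ is feasible.*

*Proof.* The cases $D_1$ and $B_0$ are trivial.

(a) View the roots of Proposition 2.1 as the edges of a graph on $\{1,\dots,n\}$, with $\pm e_a$ and $\pm2e_a$ as loops. Each component has as many edges as vertices. After sign changes, a spanning tree of a component generates the lattice of integer vectors supported there with coordinate sum zero. The remaining root has coordinate sum $\pm2$, or $\pm1$ if it is a short root of type B.

In types C and D the graph is connected, since otherwise Proposition 2.1(a) would decompose $\xi$. In type B every component contains a short root, since otherwise we could take $\Psi=D_k\times B_{n-k}$. In all cases the $\beta_j$ generate $Q$, and Proposition 2.1(b) applies with $d=1$.

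(b) Let $\xi'$ be a neighbour. The change $\pm\frac12\mapsto\mp\frac12$ in type B does not alter the datum. In every other case no root takes strictly opposite signs on the old and the new weight. So we may assume that $\xi$ and $\xi'$ are both dominant.

Choose a $\xi$-semistable point of $(G/B)^s$. By the Hilbert–Mumford criterion [MFK], semistability means that $\mu_\xi(L)\ge0$ for every isotropic subspace $L\ne0$. Here $\mu_\xi(L)$ is Mumford's number for a one-parameter subgroup with weights $1,0,-1$ on $L$, $L^\perp/L$, $U/L^\perp$. It has the form $\sum_i(\lambda_i,u_i)$, where $u_i\in\{0,\pm1\}^n$ has $\dim L$ nonzero entries and does not depend on $\xi$. In particular it is an integer.

If $\mu_\xi(L)=0$, the limit point under this subgroup is semistable. Then $\xi$ comes from a feasible tuple for the Levi subgroup associated with $L$. If $L\ne L^\perp$, this decomposes $\xi$. If $L=L^\perp$, it makes $\xi$ even. Both are excluded, so $\mu_\xi(L)\ge1$ for all $L$. Hence $\mu_{\xi'}(L)\ge0$ for all $L$. ∎

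## 4. Invariants and transversal Lagrangians

Fix an integer $R$ larger, by at least 2, than the absolute values of all coordinates under consideration. Let $M_i$ have a basis $m_y$ indexed by $y\in\frac12+\delta_i+\mathbb Z$ with $|y|\le R$. Give it a form of the same symmetry as $U$, with $\langle m_y,m_{y'}\rangle\ne0$ exactly when $y+y'=0$. Write $M_{i,>x}$ for the span of the $m_y$ with $y>x$.

The *order* of a nonzero vector of $M_i$ is the least $y$ that occurs in it. The nonzero vectors of a subspace $N$ have exactly $\dim N$ different orders. Moreover,
$$y\text{ is an order of }N^\perp\iff -y\text{ is not an order of }N. \tag{4}$$

The orthogonal sum $M=\bigoplus M_i$ has even dimension. Fix a Lagrangian subspace $Z$ of the span of the vectors $m_0\in M_i$ with $\delta_i=\frac12$. Put $M^+=Z\oplus\bigoplus M_{i,>0}$, and let $M^-$ be a Lagrangian complement containing all $m_y$ with $y<0$. The Lagrangian subspaces of $M$ form one connected *family* in type C, and two in types B and D. Let $\mathcal L^+$ be the family containing $M^-$.

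A *frame* is a $G$-translate of a fixed Witt basis $v_{\pm1},\dots,v_{\pm n}$ of $U$, together with $v_0$ in type B. Choose one frame for each $i$. Give its vectors the weights $x_i(v_{\pm a})=\pm\lambda_{i,a}$ and $x_i(v_0)=0$. Let $\Lambda\subset\operatorname{Hom}(U,M)$ consist of the maps $\phi=(\phi_i)$ with
$$\phi_i(v)\in M_{i,>x_i(v)}\quad\text{for each vector $v$ of the $i$-th frame.}$$
There is one modification in type B: the vectors $\phi_i(v_0)$ may also have $m_0$-components, provided that these together form an element of $Z$.

The space $\operatorname{Hom}(U,M)$ carries a nondegenerate symmetric form, for which $\Lambda$ is Lagrangian. For a Lagrangian $\Gamma\subset M$, put
$$K(\xi)=\Lambda\cap\operatorname{Hom}(U,\Gamma).$$
Say that a family *works* for $\xi$ if $K(\xi)=0$ for some frames and some $\Gamma$ in that family. The same then holds for generic choices.

**Lemma 4.1.** *(a) One has $\xi\in\mathcal T$ if and only if some family works for $\xi$.*

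*(b) Let $\xi\in\mathcal T$ have type D. Then $\mathcal L^+$ works. If some $\lambda_i$ has no zero coordinate, both families work.*

*Proof.* (a) Consider the spinor module $\mathbb S=\bigwedge\operatorname{Hom}(U,M^-)$ of $\operatorname{Hom}(U,M)$. The Lie algebra $\mathfrak g^s$ acts on it, with the $i$-th factor acting through $\operatorname{Hom}(U,M_i)$.

The subspace $\Lambda$ is stable under a Borel subalgebra for which the $\lambda_i$ are dominant. Half the sum of its weights is $(\lambda_1,\dots,\lambda_s)$. So its pure spinor $\sigma_\Lambda$ generates a copy of $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_s}$. This copy is spanned by the $\sigma_\Lambda$ as the frames vary.

Pairing with the pure spinor of $\operatorname{Hom}(U,\Gamma)$ defines a linear form $f_\Gamma$ on $\mathbb S$, invariant under the diagonal $\mathfrak g$. One has $f_\Gamma(\sigma_\Lambda)\neq0$ if and only if $K(\xi)=0$ [Ch]. It remains to show that the $f_\Gamma$ span the invariant forms.

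By the first fundamental theorem [Ho], the invariants of $O(U)$ or $Sp(U)$ in the exterior algebra $\mathbb S^*$ are generated in degree two. They are therefore spanned by the exponentials of the invariants of degree two. These exponentials are the $f_\Gamma$ with $\Gamma$ transversal to $M^+$, and such $\Gamma$ lie in $\mathcal L^+$.

In the orthogonal case, a suitable reflection of $M$ acts on $\mathbb S$ by a Hodge star on one tensor factor $\bigwedge U^*$. It exchanges the two families. It also exchanges the $O(U)$-invariant forms with those transforming by the determinant. So the two families together give all $SO(U)$-invariant forms.

(b) Suppose that $\lambda_i$ has no zero coordinate. The reflection of $M_i$ that exchanges $m_{\pm1/2}$, or negates $m_0$, preserves $\Lambda$ and exchanges the families. So both work.

Otherwise all weights are integral, and we may assume that $\lambda_{i,n}=0$ for all $i$. Use the standard frames. The reflection $v_n\leftrightarrow v_{-n}$ induces the diagram automorphism and fixes $\sigma_\Lambda$. By [HS, Theorem 1.1], the trace of a diagram automorphism on a space of tensor invariants, normalized to fix highest weight vectors, is the dimension of another space of invariants. It is therefore nonnegative. (For $n\le2$ this is immediate.) Our involution thus fixes a nonzero $SO(U)$-invariant vector. This vector is $O(U)$-invariant, so it is detected by some $f_\Gamma$ with $\Gamma\in\mathcal L^+$. ∎

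Since $K(\xi'\oplus\xi'')=K(\xi')\oplus K(\xi'')$ for frames adapted to the sum, we obtain the following.

**Corollary 4.2.** *If $\xi',\xi''\in\mathcal T$, then $\xi'\oplus\xi''\in\mathcal T$. In the case D⊕B we require that some weight of the type D summand has no zero coordinate.*

## 5. Joining two summands

A weight is regular if and only if the absolute values of its coordinates are distinct and, in types B and C, nonzero.

**Proposition 5.1.** *Let $\xi=\xi^1\oplus\xi^2$ be a datum on $U_1\oplus U_2$ with $\lambda_1,\lambda_2$ regular. Assume that:*

- *both summands are indecomposable;*
- *$\xi^1$ is odd, and $\xi^2$ is odd or of type B;*
- *all neighbours of $\xi^1$ and of $\xi^2$ lie in $\mathcal T$.*

*Then $\xi\in\mathcal T$.*

*Proof.* We may assume that $\lambda_1$ has no zero coordinate on $U_1$, by exchanging the summands in type D.

In type B we may also assume that neither $\lambda_1$ nor $\lambda_2$ has a coordinate $\pm\frac12$ on $U_1$. Otherwise, changing its sign writes $\xi$ as the sum of $\xi^2$ and a neighbour of $\xi^1$. Lemma 3.1(a) and Corollary 4.2 then give $\xi\in\mathcal T$.

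**Step 1: the two kernels.** In types C and D use the family $\mathcal L^+$. In type B use the family for which $\dim K(\xi^2)$ is odd.

Passing to a neighbour replaces $\Lambda$ by a Lagrangian that meets it in a hyperplane. This changes $\dim K$ by exactly one. By this parity change and Lemma 4.1, the chosen family works for all neighbours of both summands.

Fix generic frames of $U_1$ and $U_2$, and let $\Lambda^1,\Lambda^2$ be the resulting Lagrangians. For generic $\Gamma$, the space $K(\xi^j)$ is then a line $\mathbb C\phi^j$, and
$$\phi_i^j(v)\text{ has order exactly }x_i(v)+\tfrac12\quad\text{for every frame vector }v\ne v_0. \tag{5}$$
Indeed, if the order were larger, $\phi^j$ would also lie in the Lagrangian of the neighbour obtained by raising $x_i(v)$ by one.

A datum of type $B_0$ has no neighbours. In that case $\Lambda^2=M^+$, so $K(\xi^2)$ is again a line, and $\phi^2(v_0)$ is a generic vector of $M^+$.

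We include in the genericity of $\Gamma$ that each $\phi_i^j$ has its generic rank modulo each $M_{i,>y}$.

**Step 2: mixing the summands.** Suppose that $\phi_i^1(U_1)$ is not orthogonal to $\phi_i^2(U_2)$ for some $i$. Then some $X$ in the $i$-th copy of $\mathfrak g$ satisfies $\langle X\phi^1,\phi^2\rangle\neq0$, because the block $U_2\to U_1$ of $X$ is arbitrary.

Consider the pairing between $e^{tX}\Lambda$ and $\operatorname{Hom}(U,\Gamma)$. At $t=0$ both of its kernels equal $\mathbb C\phi^1\oplus\mathbb C\phi^2$. Its derivative is a nondegenerate skew form on that plane. So the pairing is nondegenerate for small $t\ne0$, and $\xi\in\mathcal T$ by Lemma 4.1.

It therefore suffices to derive a contradiction from the assumption
$$\phi_i^1(U_1)\perp\phi_i^2(U_2)\quad\text{for all $i$ and all generic }\Gamma. \tag{6}$$

**Step 3: moving $\Gamma$.** Let $A$ be an infinitesimal isometry of $M$ with $A\phi^j\in\Lambda^j$. Along the curve $e^{tA}\Gamma$, the generator of $K(\xi^j)$ can be normalized to be
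$$\phi^j+tA\phi^j+O(t^2). \tag{7}$$
This holds because its derivative minus $A\phi^j$ lies in $K(\xi^j)$. Recall also that a linear map $A:J\to M$, defined on a subspace $J$, extends to an infinitesimal isometry if $\langle Ab,b'\rangle+\langle b,Ab'\rangle=0$ on $J$. This gives the following statement.

> **(R)** Let $\phi^j$ be injective. Let $l\otimes c\in\Lambda^j$, where $l\in U_j^*$ and $c\in M_i$ is orthogonal to $\phi_i^j(U_j)$. If some $v$ satisfies $l(v)\ne0$ and $\phi_i^j(v)\in M_{i,>y}$, then $c\in\phi_i^j(U_j)+M_{i,>y}$.

Indeed, $l\otimes c=A\phi^j$ for some $A$. If the conclusion failed, the deformation (7) would raise the rank of $\phi_i^j$ modulo $M_{i,>y}$ above its generic value.

**Step 4: the regular weights.** Put $I_j=\phi^j(U_j)\subset M$, and fix $i\in\{1,2\}$. We claim that $I_j$ projects injectively to $M_i$. We also claim that the orders of its projection are those in (5), with at most one additional order. An additional order can occur only if the $i$-th frame of $U_j$ has a vector of weight zero. It then lies in $[0,p-\frac12]$, where $p\ge1$ is the smallest absolute value of a coordinate of $\lambda_i$ on the other summand.

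If no frame vector has weight zero, the claims follow from (5) and regularity. Otherwise choose one such vector $v_*$. The remaining $\dim U_j-1$ frame vectors have images of distinct orders. If $\phi^j$ is not injective, they account for all of $I_j$, and the claims follow.

So let $\phi^j$ be injective. Regularity and our preliminary reductions give $p\ge1$. Put $y_0=p-\frac12>0$. Suppose that $\phi_i^j(U_j)$ has no additional order $\le y_0$. Then some $v$ with $v_*$-coordinate $1$ satisfies $\phi_i^j(v)\in M_{i,>y_0}$.

By regularity, $-y_0$ is not an order of $\phi_i^j(U_j)$. By (4), some vector $c$ of order $y_0$ is orthogonal to this space. Apply (R) with $l$ the $v_*$-coordinate. It shows that $y_0$ is an order of $\phi_i^j(U_j)$. But $-y_0$ is an order for the other summand by (5), which contradicts (6).

Hence there is an additional order $\le y_0$. It is nonnegative because $\phi_i^j(v_*)$ has nonnegative order. This proves the claims.

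It follows that the two summands have disjoint sets of orders in $M_i$. So the sum $I_1\oplus I_2$ is direct and projects injectively to $M_i$. Taking $i=1$ also shows that $\phi^1$ is injective.

**Step 5: a dimension count.** Put $H=(U_1\otimes I_2)^*$. For each $i$, consider the maps $\psi_i:U_1\to M_i$ that belong to $\Lambda^1$ and satisfy
$$\langle\psi_iu,\phi_i^1u'\rangle+\langle\phi_i^1u,\psi_iu'\rangle=0\qquad(u,u'\in U_1). \tag{8}$$
Let $H_i\subset H$ be the space of the resulting forms $(u,b)\mapsto\langle\psi_iu,b\rangle$.

The sum of the $H_i$ is direct. To see this, suppose that the forms of $\psi_1,\dots,\psi_s$ sum to zero. Then there is an infinitesimal isometry $A$ with $A\phi^1=\sum\psi_i$ and $A\phi^2=0$. Differentiating (6) by means of (7) shows that each of the forms vanishes.

Next, $\dim H_i\ge\frac12\dim H$ for $i=1,2$. Choose bases of the projections of $I_1$ and $I_2$ whose vectors all have different orders. Extend them to a basis of $M_i$ with the same property. If a basis vector $b$ has order $y$, its dual basis vector $b^\vee$ has order $-y$.

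Let $b$ come from $I_2$, and let $v$ be a frame vector of $U_1$ with $x_i(v)+y<0$. The map sending $v$ to $b^\vee$ and the other frame vectors to zero belongs to $\Lambda^1$ and satisfies (8). Different pairs $(v,b)$ give linearly independent elements of $H_i$. We count these pairs.

- The orders from (5) are $y=x'+\frac12$, where $x'$ ranges over a set symmetric about zero. By regularity, $x_i(v)+x'$ is a nonzero integer. So exactly half of these pairs qualify.
- For an additional order $y\le p-\frac12$, every $v$ of negative weight qualifies. These are again half of the frame vectors.

This proves the bound. Consequently $H=H_1\oplus H_2$, and
$$H_i=0\quad\text{for all }i\ge3. \tag{9}$$

**Step 6: a third weight.** Some $\lambda_i$ with $i\ge3$ is nonzero on $U_1$. Otherwise feasibility would make the first two weights of $\xi^1$ dual to each other, and $\xi^1$ would be even. Fix such an $i$, and let $x>0$ be the largest weight of a vector in the $i$-th frame of $U_1$.

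The least order of $\phi_i^1(U_1)$ is $\frac12-x$. The least order $y'$ of $\phi_i^2(U_2)$ is at most $\frac12$ by Step 1. Since $\frac12-x+y'$ is an integer less than 1, it is at most $0$. Choose $b'\in\phi_i^2(U_2)$ of order $y'$.

Let $b\in\phi_i^1(U_1)$ have any order $y$ with $y+y'\le0$. By (6), $y+y'<0$. Identify the infinitesimal isometries of $M_i$ with $\operatorname{Sym}^2M_i$ in type C, and with $\bigwedge^2M_i$ otherwise. The product $A=m_{-y}m_{-y'}$ raises orders. So $A\phi_i^1$ belongs to $\Lambda^1$ and satisfies (8). Moreover $\langle Ab,b'\rangle\ne0$, unless $M_i$ is orthogonal and $y=y'$. In type C this contradicts (9).

In the orthogonal case, (9) forces $y'=\frac12-x<0$, and forces this to be the only order of $\phi_i^1(U_1)$ below $x$. By (5), all vectors in the $i$-th frame of $U_1$ then have weight $\pm x$. The image of $\phi_i^1$ in the quadratic space
$$M'=M_{i,>-x}/M_{i,>x},\qquad\dim M'=2x\ge2,$$
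is a line $\mathbb Cb$.

Identify $M'$ with the span of the $m_y$ with $|y|<x$. Then $\mathfrak{so}(M')$ preserves $\Lambda^1$, so (9) gives $b\wedge b'=0$ in $\bigwedge^2M'$. By (6), $b$ is isotropic in $M'$. There are two cases.

Suppose that $\dim M'\ge3$. Choose $c\in b^\perp\setminus\mathbb Cb$ in $M'$. Feasible data of type $D_1$ are even, so $U_1$ has at least two frame vectors of weight $-x$. Some nonzero combination $v$ of them maps to zero in $M'$. Choose $l$ with $l(v)\neq0$ that vanishes on the frame vectors of weight $x$. Then $l\otimes c$ contradicts (R).

Suppose that $\dim M'=2$. Being isotropic of order $-\frac12$, the vector $b$ is a multiple of $m_{-1/2}$ in $M'$. The reflection exchanging $m_{\pm1/2}$ preserves $\Lambda^1$ and carries $\Gamma$ to a generic member of the other family. For that family, $\phi_i^1(U_1)$ therefore has no vector of order $-\frac12$. However, $\lambda_1$ has no zero coordinate on $U_1$. By Lemma 4.1(b), both families work for the neighbours of $\xi^1$ obtained by changing $\lambda_i$. So (5) holds for $\phi_i^1$ in both families, which is a contradiction. ∎

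## 6. Proof of Theorem 1

We prove the following by induction on $\dim U$: a feasible datum $\xi$ that is even or of type B, with $\lambda_1,\lambda_2$ regular, lies in $\mathcal T$. Regularity passes to summands.

Write $\xi$ as a sum of indecomposable data. If there is only one summand, use Lemma 3.1(a). Suppose that some proper nonempty partial sum is even. Then it and its complement lie in $\mathcal T$ by induction, and Corollary 4.2 applies. Such a partial sum exists whenever there are at least three summands.

The remaining case is $\xi=\xi^1\oplus\xi^2$, where both summands are indecomposable, $\xi^1$ is odd, and $\xi^2$ is odd or of type B. By Proposition 5.1, it suffices to show that every neighbour $\eta$ of either $\xi^j$ lies in $\mathcal T$. We cannot apply induction to $\eta$ directly, since one of its first two weights may be singular.

The datum $\eta$ is feasible by Lemma 3.1(b), and it is even or of type B. If it is indecomposable, use Lemma 3.1(a). Otherwise write $\eta=\eta'\oplus\eta''$, where $\eta'$ is indecomposable and contains the changed coordinate, and $\eta''$ is feasible.

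Suppose that $\eta'$ is odd or of type B. By Lemma 3.1(b), it stays feasible when the change is undone. This decomposes $\xi^j$, which is impossible.

Hence $\eta'$ is even, and it lies in $\mathcal T$ by Lemma 3.1(a). The datum $\eta''$ is even or of type B, and its first two weights are regular. So it lies in $\mathcal T$ by induction. In type B, one of the first two weights of $\eta'$ is unchanged and thus has no zero coordinate. Corollary 4.2 now gives $\eta\in\mathcal T$. ∎

## 7. Proof of Theorem 4

We first show that if $\xi$ is feasible and admissible, and $\eta\in\mathcal T$ has all its weights regular, then
$$\xi+n\eta\in\mathcal T\quad\text{for all large }n. \tag{10}$$

Let $X=(G/B)^s$, with Borel–Weil line bundles $L_\xi$ and $L_\eta$. Choose an invariant section $f\ne0$ of the ample bundle $L_\eta$. Choose a closed orbit $Gx$ in the affine open set $X_f$.

By the Kempf–Ness theorem [MFK], we may take $x$ to correspond to regular elements $A_1,\dots,A_s$ of the compact Lie algebra with sum zero. Its stabilizer $S$ is the complexification of their common centralizer. Use the maximal torus centralizing $A_1$. Then $S$ is the intersection of the kernels of the roots that occur in $A_2,\dots,A_s$. So the characters of the torus that are trivial on $S$ form a lattice generated by roots.

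Let $N$ be the normal space to the orbit at $x$. Filter $H^0(X_f,L_\xi)^G$ by order of vanishing along the orbit. Since $X_f$ is smooth and affine and $G$ is reductive, the graded pieces are
$$(L_{\xi,x}\otimes\operatorname{Sym}^kN^*)^S .$$

Let $\Pi$ be the monoid generated by the roots whose restriction to $S$ is trivial or is a weight of $N$. Lift the character of $L_{\xi,x}$ to a weight $\chi$. It lies in $Q$ by admissibility. The filtration shows that $H^0(X_f,L_\xi)^G\ne0$ if and only if $\chi\in\Pi$. By feasibility, some positive multiple of $\chi$ lies in $\Pi$.

Up to trivial summands, $N\oplus N^*\cong\mathfrak g^{\oplus(s-2)}$ as $S$-modules. So $\Pi$ contains $\alpha$ or $-\alpha$ for each root $\alpha$, and $\Pi\cap\Phi$ is a parabolic set of roots. For a suitable base and a subset $J$ of its indices, it follows that
$$\Pi=\sum_{i\in J}\mathbb Z\alpha_i+\sum_{i\notin J}\mathbb Z_{\ge0}\alpha_i .$$
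This monoid is saturated in $Q$, so $\chi\in\Pi$. Multiplying the resulting invariant section by a large power of $f$ proves (10).

Now suppose that Theorem 4 fails. Then there are feasible admissible tuples $\xi_m\notin\mathcal T$ all of whose coordinates in the fundamental weights tend to infinity. Let $\eta_1,\dots,\eta_q$ generate $\mathcal T$. The feasible admissible tuples form a finite union of translates of $\mathcal T$. After passing to a subsequence and absorbing the bounded coefficients, we can write
$$\xi_m=\xi+\sum_{j\in I}n_{m,j}\eta_j,$$
where $\xi$ is feasible and admissible and each $n_{m,j}$ tends to infinity. The tuple $\eta=\sum_{j\in I}\eta_j$ has all its weights regular. By (10), $\xi_m\in\mathcal T$ for large $m$, which is a contradiction. ∎

## References

[BJ] R. Biswal, S. Jeralds, *Components of $V(m\rho)\otimes V(n\rho)$*, arXiv:2605.29802.

[BK06] P. Belkale, S. Kumar, *Eigenvalue problem and a new product in cohomology of flag varieties*, Invent. Math. 166 (2006).

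[BK10] P. Belkale, S. Kumar, *Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups*, J. Algebraic Geom. 19 (2010).

[BS] A. Berenstein, R. Sjamaar, *Coadjoint orbits, moment polytopes, and the Hilbert–Mumford criterion*, J. Amer. Math. Soc. 13 (2000).

[BZ] A. Berenstein, A. Zelevinsky, *Triple multiplicities for $sl(r+1)$ and the spectrum of the exterior algebra of the adjoint representation*, J. Algebraic Combin. 1 (1992).

[Ch] C. Chevalley, *The Algebraic Theory of Spinors*, Columbia University Press, 1954.

[CKM] R. Chirivì, S. Kumar, A. Maffei, *Components of $V(\rho)\otimes V(\rho)$*, Transform. Groups 22 (2017).

[Dy] M. Dyer, *Hecke algebras and shellings of Bruhat intervals*, Compositio Math. 89 (1993).

[Ho] R. Howe, *Remarks on classical invariant theory*, Trans. Amer. Math. Soc. 313 (1989).

[HS] J. Hong, L. Shen, *Tensor invariants, saturation problems, and Dynkin automorphisms*, Adv. Math. 285 (2015).

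[KM06] M. Kapovich, J. Millson, *Structure of the tensor product semigroup*, Asian J. Math. 10 (2006).

[KM08] M. Kapovich, J. Millson, *A path model for geodesics in Euclidean buildings and its applications to representation theory*, Groups Geom. Dyn. 2 (2008).

[KT] A. Knutson, T. Tao, *The honeycomb model of $GL_n(\mathbb C)$ tensor products I*, J. Amer. Math. Soc. 12 (1999).

[Li] P. Littelmann, *A Littlewood–Richardson rule for symmetrizable Kac–Moody algebras*, Invent. Math. 116 (1994).

[MFK] D. Mumford, J. Fogarty, F. Kirwan, *Geometric Invariant Theory*, 3rd ed., Springer, 1994.

[OAI] OpenAI, *Tensor saturation for even spin groups*, preprint, September 2026, github.com/openai/math.

[Sa] S. Sam, *Symmetric quivers, invariant theory, and saturation theorems for the classical groups*, Adv. Math. 229 (2012).

[ST] H. Seppänen, V. Tsanov, *Geometric invariant theory for principal three-dimensional subgroups acting on flag varieties*, arXiv:1503.07105.
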